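\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zp}{\mathcal O}
\newcommand{\X}{\mathcal X}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hess}{Hess}
\numberwithin{equation}{section}

\begin{document}
\title{Abelian $(p^3,p^3,p^3,1)$-relative difference sets and their classification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the Dembowski--Ostrom conjecture over $\F_{p^3}$ for all sufficiently large primes $p$: every planar function on this field is quadratic. More generally, we show that for such $p$ every abelian $(p^3,p^3,p^3,1)$-relative difference set is equivalent to the graph of $x^2$ or of $x^{p+1}$. Hence a projective plane of order $p^3$ with an abelian collineation group of order $p^6$ is a translation plane or the dual of one. The main tool is a $p$-adic identity which relates the divisibility of character sums to Hessians.
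\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be an abelian group of order $q^2$ with a subgroup $U$ of order $q$. A $q$-subset $D$ of $G$ is a \emph{$(q,q,q,1)$-relative difference set} (RDS) if the differences of distinct elements of $D$ are exactly the elements of $G\setminus U$. Two RDSs are \emph{equivalent} if a group isomorphism maps one onto a translate of the other. A projective plane of order $q$ with an abelian collineation group of order $q^2$ is a translation plane, the dual of one, or the \emph{shift plane} of such an RDS \cite{DP,GS}.

For $q$ even, $G$ must be $\Z_4^n$ \cite{Ganley}. Zhou \cite{Zhou} represented these RDSs by polynomials, showed that the semifield planes among them correspond to the quadratic polynomials, and asked whether there are others. We consider the older version of this question, in which $q$ is odd. Then $q=p^n$ for a prime $p$, and $G$ has rank at least $n+1$ \cite{BJS}. It is known that $G$ is elementary abelian for $n\le2$, see \cite{MP}. If $G$ is elementary abelian, then $D$ is the graph of a \emph{planar function} $f:\F_p^n\to\F_p^n$. This means that $x\mapsto f(x+a)-f(x)$ is bijective for every $a\ne0$.

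We call $f$ \emph{quadratic} if its coordinates are polynomials of degree at most $2$. Equivalently, $f$ is a Dembowski--Ostrom polynomial over $\F_{p^n}$ plus an affine map. The \emph{Dembowski--Ostrom conjecture}, which goes back to \cite{DO}, says that all planar functions are quadratic. It fails for $p=3$ \cite{CM} and is open for $p\ge5$. It was proved for $n=1$ by Gluck \cite{Gluck}, Hiramine \cite{Hiramine}, and R\'onyai and Sz\H onyi \cite{RS}. The published results for $n>1$ assume that $f$ has a special form. For monomials, the case $n=3$ is due to Bergman, Coulter and Villa \cite{BCV}, and the case that $n$ is a power of $2$ and $p>5$ was completed by Beierle and Beyne \cite{BB}. Polynomials which are planar over infinitely many fields are studied in \cite{CSZ,Zieve}. The parallel problem for abelian groups of order $q(q-1)$ was recently solved by Low and Schmidt \cite{LS}.

Our main result assumes nothing about the form of $f$ or the structure of $G$.

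\begin{theorem}\label{th:main}
There is a constant $p_0$ such that, for every prime $p>p_0$, every planar function on $\F_{p^3}$ is quadratic. Furthermore, every $(p^3,p^3,p^3,1)$-RDS in an abelian group is equivalent to
$$\{(x,x^2):x\in\F_{p^3}\}\quad\text{or}\quad\{(x,x^{p+1}):x\in\F_{p^3}\}.$$
\end{theorem}

\begin{corollary}
For $p>p_0$, a shift plane of order $p^3$ is Desarguesian or a commutative twisted field plane. Every projective plane of order $p^3$ with an abelian collineation group of order $p^6$ is a translation plane or the dual of one.
\end{corollary}

We do not compute $p_0$, and we do not settle the conjecture for $n>3$. The results of Sections \ref{se:div} and \ref{se:var} hold in every dimension.

In Section \ref{se:group} we show that $G$ is elementary abelian. In Section \ref{se:div} we prove the $p$-adic identity. We use it in Section \ref{se:var} to place $D$ on varieties of bounded degree. Sections \ref{se:comp} and \ref{se:sign} determine the signs of the character sums of $D$. In Section \ref{se:lines} we restrict $f$ to lines and complete the proof.

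Throughout, $p$ is a large prime, $\K$ is the algebraic closure of $\F_p$, and \emph{rational} means defined over $\F_p$. We write $\eta$ for the quadratic character of $\F_p$, and we put $\zeta=\exp(2\pi i/p)$ and $\gamma=\sum_t\eta(t)\zeta^t$, so that $\gamma^2=\eta(-1)p$.

\section{The structure of $G$}\label{se:group}

Let $D$ be an abelian $(p^n,p^n,p^n,1)$-RDS. Since its nonzero differences are distinct, $D$ meets a coset of a subgroup of order $p$ in at most $\sqrt p+1$ points. For a nontrivial character $\chi$ we have $\chi(D)=0$ if $\chi$ is trivial on $U$, and $|\chi(D)|^2=p^n$ otherwise. In the second case
\begin{equation}\label{eq:char}
\chi(D)=\gamma^n\cdot(\text{a root of unity}).
\end{equation}
This follows from Kronecker's theorem, because only one prime lies above $p$ in the cyclotomic field concerned; compare \cite{KSW}.

\begin{proposition}\label{pr:group}
If $n=3$, then $G$ is elementary abelian.
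\end{proposition}
\begin{proof}
Let $K=\{z\in G:pz=0\}$ have index $p^k$, and let $D_1,D_2,\dots$ be the nonempty intersections of $D$ with the cosets of $K$. Counting differences gives
\begin{equation}\label{eq:blocks}
\sum_i|D_i|^2\le p^3+p^{6-k}.
\end{equation}

Suppose that $k=1$. At least $p^6-p^5-p^3$ characters $\chi$ have order $p^2$ and are nontrivial on $U$. The values of such a $\chi$ on coset representatives of $K$ are linearly independent over $\mathbb Q(\zeta)$. By \eqref{eq:char}, exactly one $\chi(D_i)$ is nonzero. On the other hand $\sum_\chi|\chi(D_i)|^4\le2p^6|D_i|^2$. Hence $p^6-p^5-p^3\le2(p^3+p^5)$, which is false.

Suppose that $k\ge2$. Let $\omega$ be a primitive $p^6$-th root of unity, and normalize the valuation above $p$ by $v(p)=1$. Say that $\varphi:G\to\F_p$ has \emph{cost} at most $c$ if it is the reduction of a $\Z[\omega]$-valued function $\sum a_\chi\chi$ with all $v(a_\chi)\ge-c$. Cost is subadditive under products. By \eqref{eq:char}, a function of cost less than $3/2$ sums to $0$ over $D$.

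Let $t$ be the coordinate on a cyclic direct factor $\Z_{p^a}$ of $G$, let $\xi$ be a primitive $p^a$-th root of unity, and let $l\le p^{a-1}$. The Gaussian binomial coefficient
$$\prod_{i=1}^l\frac{\xi^{t-i+1}-1}{\xi^i-1}$$
reduces to $\binom tl$, and its denominator has valuation at most $a/(p-1)$. So the indicator function of $K$ has cost at most $6/(p-1)$. The coordinate $\binom t{p^{a-1}}$ of the vector space $K$ has cost at most $a/(p-1)$.

By \eqref{eq:blocks}, some $D_i$ has at most $1+p^{3-k}$ elements, and we may assume that $0\in D_i$. We cover $D_i\setminus\{0\}$ by affine hyperplanes of $K$ which miss $0$. If $k\ge3$, one is enough. If $G=\Z_{p^2}^2\times\Z_p^2$, we cover two linearly independent points at a time, until at most $\sqrt p+1$ points remain. If $G=\Z_{p^3}\times\Z_p^3$, we cover the points singly, and for all but $\sqrt p+1$ of them we need only the last three coordinates. In each case the product of the equations of these hyperplanes and the indicator of $K$ has cost at most $1+o(1)$. It is nonzero at exactly one point of $D$, a contradiction.
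\end{proof}

\section{Divisible functions}\label{se:div}

For $w:\F_p^N\to\Z[\zeta]$ put $\hat w(\chi)=\sum_zw(z)\zeta^{\chi\cdot z}$. We call $w$ \emph{$e$-divisible} if $\gamma^e$ divides every $\hat w(\chi)$, and we then write $m=e(p-1)/2$. Sets are identified with their indicator functions, so the graph of a planar function on $\F_p^n$ is $n$-divisible. Let $\Zp$ be the ring of $p$-adic integers and $\tau:\F_p\to\Zp$ the Teichm\"uller lift, applied to vectors coordinatewise. The first lemma is a standard use of Gauss sums, as in \cite{Ax,BB}.

\begin{lemma}\label{le:moment}
If $w$ is $e$-divisible and $P\in\Zp[X_1,\dots,X_N]$ has degree at most $d\le m$, then $(\zeta-1)^{m-d}$ divides $\sum_zw(z)P(\tau z)$.
\end{lemma}
\begin{proof}
The sum $\Theta=\sum_{t\ne0}\tau(t)^{-1}\zeta^t$ is congruent to $1-\zeta$ modulo $(\zeta-1)^2$, and $\Theta\tau(x)=\sum_{t\ne0}\tau(t)^{-1}\zeta^{tx}$. Hence $\Theta^dP(\tau z)$ is an integral combination of characters.
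\end{proof}

Let $M<p$, $\tilde A=\Zp[T_1,\dots,T_M]/(T_1^p,\dots,T_M^p)$ and $A=\tilde A/p\tilde A$. For $F\in A$, let $\langle F\rangle$ be the coefficient of $(T_1\cdots T_M)^{p-1}$. It is invariant under $\mathrm{GL}_M(\F_p)$. If $Q\in A$ lies in $(T)^2$ and $\tilde Q$ is a lift, then $\tilde Q^p\in p\tilde A$, and
$$Q'=\tilde Q^p/p\bmod p$$
does not depend on the lift. The map $Q\mapsto Q'$ commutes with linear substitutions $T\mapsto L(T)$. Indeed, for a lift in $(T)^2\Z[T]$ we have $\tilde Q^p=\tilde Q(T^p)+pF(T)$ with $F$ integral, and $\tilde Q(L(T)^p)\in p^2\tilde A$. Both operations are familiar from Fedder's criterion and its extension to quasi-$F$-splitting \cite{Fedder,KTY}.

\begin{lemma}\label{le:socle}
Let $0\le\rho\le M$ and write $\mu=\rho(p-1)/2=a+pi$ with $0\le a<p$. Let $L_1,\dots,L_{M-\rho}\in(T)$ and $Q\in(T)^2$. If the linear parts of the $L_k$ are independent, let $h$ be $\eta$ of the discriminant of the quadratic part of $Q$ on their common kernel. Otherwise let $h=0$. Then
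$$\Bigl\langle Q^a(Q')^i\prod_kL_k^{p-1}\Bigr\rangle=c\,h,$$
where $c\in\F_p^*$ depends only on $p$ and $\rho$.
\end{lemma}
\begin{proof}
The product has order at least $M(p-1)$, so only the linear parts of the $L_k$ and the quadratic part of $Q$ matter. If the former are dependent, the product is zero. Otherwise we may assume that they are $T_{\rho+1},\dots,T_M$, and that $Q\equiv\sum_{s\le\rho}a_sT_s^2$ modulo these. As $Q^a(Q')^i$ is the reduction of $\tilde Q^\mu/p^i$, the coefficient is
$$\frac{\mu!}{p^i\,((p-1)/2)!^{\rho}}\prod_sa_s^{(p-1)/2}.$$
Since $\mu<p^2$, the first factor is prime to $p$.
\end{proof}

The next lemma is our main tool. We write $X=(X_1,\dots,X_N)$ and $Y=(Y_1,\dots,Y_M)$.

\begin{lemma}\label{le:identity}
Let $w:\F_p^N\to\Z$ be $e$-divisible and let $s,d\ge1$. Let $S,P_1,\dots,P_M\in\F_p[X]$ have degree at most $s$, and put $y(z)=P(z)/S(z)$. Let $Q,L_1,\dots,L_{M-\rho}\in\F_p[X,Y]$ have degree at most $1$ in $X$ and at most $d$ in $Y$, and suppose that only $\ell$ of the $L_k$ involve $X$. Assume that, whenever $w(z)\ne0$ and $S(z)\ne0$,
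$$L_k(z,y(z)+T)\in(T),\qquad Q(z,y(z)+T)\in(T)^2,$$
and let $h(z)$ be the value attached to these elements in Lemma \ref{le:socle}. Then there are a constant $C=C(M)$ and an integer $1\le r\le Cd$ such that
$$\sum_{S(z)\ne0,\ y(z)=y_0}w(z)S(z)^rh(z)F(z)=0\quad\text{in }\F_p$$
for all $y_0\in\F_p^M$ and all $F\in\F_p[X]$ with $\deg F+(\rho/2+\ell)(p-1)+Csd<m$.
\end{lemma}
\begin{proof}
Lift all polynomials to $\Z$ without raising their degrees, and put
$$\delta=\frac{Q(X,Y)^p-Q(X^p,Y^p)}p,\qquad E=S^{d+1}Q(X,P/S)\in\Z[X].$$
Then $p$ divides $E(\tau z)$ on the whole support of $w$. Take $z$ in the support with $S(z)\ne0$. Put $y=y(z)$ and $\alpha=E(\tau z)/(pS(\tau z)^{d+1})$. The $Y$-gradient of $Q$ vanishes modulo $p$ at $(z,y)$. Hence $Q(\tau z,Y)\equiv p\alpha\pmod{p^2}$ for every $Y\in\tilde A^M$ congruent to $y$ modulo $p$. Taking $Y=(\tau y+T)^p$ coordinatewise, we get
$$Q(z,y+T)'=\delta(z,y+T)+\alpha\quad\text{in }A.$$

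Write
$$Q^a(\delta+\alpha)^i\prod_kL_k^{p-1}\prod_{k=1}^M\bigl(1-(Y_k-y_{0k})^{p-1}\bigr)=\sum_{t=0}^i\alpha^tH_t(X,Y).$$
By Lemma \ref{le:socle}, $\sum_t\alpha^t\langle H_t(z,y+T)\rangle$ equals $c\,h(z)$ if $y=y_0$, and $0$ otherwise. We have
$$\deg_XH_t\le\mu+\ell(p-1)-pt,\qquad\deg_YH_t\le2Mdp.$$
By Lucas' theorem, $\langle(y+T)^\beta\rangle$ is zero unless $\beta_k=p\beta_k'+p-1$ for all $k$, and then it equals $y^{\beta'}$. Thus taking the coefficient divides the degree in $Y$ by $p$.

Put $r=2Md+(d+1)i+1$. Then $c$ times the sum in the lemma is the reduction of
$$\sum_{t=0}^ip^{-t}\sum_{z\in\F_p^N}w(z)\,(FK_tE^t)(\tau z),$$
where $K_t\in\Z[X]$ is a multiple of $S$ of degree at most $\mu+\ell(p-1)-pt+sr$. For a suitable $C$, the degree of $FK_tE^t$ is less than $m-pt$. The inner sum lies in $\Zp$, so it is divisible by $p^{t+1}$ by Lemma \ref{le:moment}.
\end{proof}

\begin{corollary}\label{co:hess}
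There is $c_0=c_0(N)>0$ with the following property. Let $w:\F_p^N\to\Z$ be $e$-divisible, and suppose that $p\nmid w(z_0)$. Let $E_0,\dots,E_{N-j}\in\F_p[X]$ have degree at most $c_0p$ and vanish on the support of $w$. Suppose that $E_1,\dots,E_{N-j}$ have independent gradients at $z_0$, and that $\Hess E_0(z_0)$ has rank $\rho$ on the common kernel of these gradients. Then $2j-\rho\ge e$.
\end{corollary}
\begin{proof}
Take $S=F=1$, $P=X$, $y_0=z_0$ and $Q=E_0(Y)+\nabla E_0(Y)\cdot(X-Y)$. As the $L_k$, take $E_1(Y),\dots,E_{N-j}(Y)$ and $j-\rho$ linear forms in $Y-X$, chosen so that $h(z_0)\ne0$. If $2j-\rho\le e-1$ and $c_0$ is small, then Lemma \ref{le:identity} gives $w(z_0)h(z_0)=0$ in $\F_p$, a contradiction.
\end{proof}

\section{Varieties through $D$}\label{se:var}

\begin{theorem}\label{th:dense}
For each $N$ there is $c>0$ such that the following holds for $p>1/c$. Let $w:\F_p^N\to\Z$ be $e$-divisible with support $\X$, and let $S\in\F_p[X]$ have degree at most $cp$. Suppose that $\X_S=\{z\in\X:S(z)\ne0\}$ is nonempty and that $w$ is prime to $p$ on $\X_S$. Then there are an irreducible variety $Z\subseteq\K^N$ of dimension $j$ and an affine subspace $\Lambda\subseteq\F_p^N$ of dimension $\ell$ such that
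$$j+\ell\ge e,\qquad|\X_S\cap Z|\ge c\deg(Z)\,p^j,\qquad|\X_S\cap\Lambda|\ge cp^\ell.$$
\end{theorem}

For $W\subseteq\K^N$, let $I_t(W)$ be the space of polynomials of degree at most $t$ which vanish on $W$, and let $H_W(t)$ be its codimension. If $W$ is a variety of pure dimension $j$, then it has at most $\deg(W)p^j$ rational points, and $H_W(t)\le\deg(W)\binom{t+j}j$ by Chardin \cite{Chardin}.

Let $F_1,\dots,F_r$ be polynomials in $y_1,\dots,y_r$ over a field $K$. Write $F_i(y)-F_i(y')=\sum_sA_{is}(y_s-y_s')$ using divided differences, and let $\Delta(y,y')=\det(A_{is})$ be the \emph{Bezoutian}. Let $B$ be the product of the local rings of $K[y]/(F)$ at finitely many isolated zeros. By Scheja and Storch \cite{SS}, the map $\varphi\mapsto(\mathrm{id}\otimes\varphi)\Delta$ from $\mathrm{Hom}_K(B,K)$ to $B$ is bijective. Hence, if all $\deg F_i\le d$, then $B$ is spanned by the monomials of degree at most $rd$. Part (1) of the next lemma is a version of the bound of Chardin and Philippon \cite{CP}.

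\begin{lemma}\label{le:hilbert}
Let $W\ne\emptyset$ be a union of $j$-dimensional components of a variety defined by polynomials of degree at most $d$, where $d\ge1$.
\begin{enumerate}
\item For $t\ge Nd$ we have $H_W(t)\ge\deg(W)\binom{t-Nd+j}j$.
\item At the generic point of some component of $W$, the gradients of the elements of $I_{2N^2d}(W)$ span a space of dimension $N-j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $N-j$ general linear combinations $F_i$ of the defining polynomials. Take general coordinates $(x,y)\in\K^j\times\K^{N-j}$ and put $K=\K(x)$. Each component $Z$ of $W$ is an isolated zero of $(F)$ over $K$, of degree $\deg Z$. Form $B$ from these zeros. Every quotient $B'$ of $B$ has a $K$-basis of monomials of degree at most $Nd$. So the polynomials of degree at most $t$ span a $\K$-subspace of $B'$ of dimension at least $\dim_K(B')\binom{t-Nd+j}j$. Taking $B'=\prod\K(Z)$ gives (1).

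Now let $t=2N^2d$ and $B'=B/(I_t(W))$. If (2) fails, no local factor of $B'$ is a field. Then $H_W(t)\ge2\deg(W)\binom{t-Nd+j}j>\deg(W)\binom{t+j}j$, contrary to Chardin's bound.
\end{proof}

\begin{lemma}\label{le:separate}
Let $E_1,\dots,E_r$ have degree at most $t$ and zero set $V$. Let $Z$ be a component of $V$ on which their gradients are generically independent. Then some polynomial of degree at most $rt$ vanishes on $V\setminus Z$ but not on $Z$.
\end{lemma}
\begin{proof}
Take general coordinates $(x,y)\in\K^{N-r}\times\K^r$, and write the Bezoutian with respect to $y$ as $\sum_\beta\Delta_\beta(x,y)y'^\beta$. Let $\Tr$ be the trace from $\K(Z)$ to $\K(x)$. By projective Noether normalization, $\Tr(y^\beta)$ is a polynomial of degree at most $|\beta|$. The value of $\sum_\beta\Delta_\beta\Tr(y^\beta)$ at $(x,y)$ is the sum of $\Delta(y,y')$ over the points $(x,y')$ of $Z$, with multiplicities. If $(x,y)\in V$, the terms with $y'\ne y$ vanish, and a term with $y'=y$ is $\det(\partial E/\partial y)$. So this polynomial has the required properties.
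\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dense}]
Implied constants depend only on $N$. Fix a large constant $L$. Then fix $c_1>0$ with $L^{N+1}c_1\le\min(c_0,1/2)$, and take $c\le c_1/2$.

\emph{Step 1: the variety.} We descend through degree scales, as is usual in the polynomial method; compare \cite{Walsh}. We change $S$, $d$ and $j$ while keeping three properties: $\deg S\le d$, the set $\X_S$ is nonempty, and the zero set of $I_d(\X_S)$ has dimension at most $j$ outside $\{S=0\}$. Initially $d=\lfloor c_1p\rfloor$ and $j=N$.

Let $W$ be the union of those $j$-dimensional components of the zero set of $I_{Ld}(\X_S)$ on which $S$ does not vanish. It is rational. Put $t=2N^2d$. If some rational $S'\in I_t(W)$ does not vanish on $\X_S$, replace $(S,d,j)$ by $(SS',Ld,j-1)$. This happens at most $N$ times. When it stops, we have $W\neq\emptyset$ and
$$I_t(W)\subseteq I_t(\X_S),\qquad I_{Ld}(\X_S)\subseteq I_{Ld}(W).$$
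By Lemma \ref{le:hilbert}(2) there are a component $Z$ of $W$ and rational $E_1,\dots,E_{N-j}\in I_t(\X_S)$ whose gradients are generically independent on $Z$. Multiplying by the polynomial of Lemma \ref{le:separate}, we see that
\begin{equation}\label{eq:dense}
I_{Ld-Nt}(\X_S\cap Z)=I_{Ld-Nt}(Z).
\end{equation}

\emph{Step 2: the Hessian.} Split the coordinates as $X=(x,y)\in\K^j\times\K^{N-j}$ so that $J=\det(\partial E/\partial y)$ does not vanish on $Z$. Let $D_1,\dots,D_j$ be the commuting derivations of $\K(Z)$ dual to $x_1,\dots,x_j$. For $u\in\F_p^{N-j}$ put $A_u=(D_aD_b(u\cdot y))_{a,b}$. Fix $u$ for which the rank $\rho$ of $A_u$ is maximal, and put $\ell=j-\rho$. The entries of $A_u$ are rational polynomials of degree $O(d)$ divided by $J^3$.

By \eqref{eq:dense} there is $z_0\in\X_S\cap Z$ at which $J\ne0$ and $A_u$ has rank $\rho$. Let $E_0$ be the linear combination of the $E_i$ whose $y$-gradient at $z_0$ is $-u$. Its Hessian on the tangent space at $z_0$ is $A_u(z_0)$. Corollary \ref{co:hess}, applied to the polynomials $SE_i$, gives $j+\ell\ge e$.

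\emph{Step 3: the subspace.} We follow the classical proof that the fibres of a Gauss map are linear \cite{GH}, keeping track of degrees. The minors of $A_u$ have degree less than $p$ in $u$. So $A_u+\lambda A_{u'}$ has rank $\rho$ for every $u'$ and an indeterminate $\lambda$. It follows that $A_{u'}(\kappa,\kappa')=0$ for all $\kappa,\kappa'\in\ker A_u$.

Regard vectors as derivations, and let $T$ be the symmetric tensor of third derivatives of $u\cdot y$. Differentiating $A_u(\kappa,\kappa')=0$ gives $T(\kappa,\kappa',\cdot)=0$. Differentiating $A_u\kappa'=0$ along $\kappa$ then shows that the derivative of $\kappa'$ along $\kappa$ lies in $\ker A_u$.

After renumbering, $\ker A_u$ has a basis $\kappa_a=D_a+\sum_{b>\ell}c_{ab}D_b$, where $a\le\ell$. For this basis the derivatives just mentioned must be zero. So the independent vectors $v_a=\kappa_a(X)$ satisfy $\kappa_b(v_a)=0$ for all $a,b$. Write $v_a=N_a/M$ with rational polynomials of degree $O(d)$.

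Suppose that a polynomial $P(X,v_1,\dots,v_\ell)$, of degree less than $p$ in $X$, vanishes in $\K(Z)$. By Taylor's formula, so does $P(X+\sum s_av_a,v_1,\dots,v_\ell)$ for all $s\in\K^\ell$. Apply this to the $E_i$ and to $Mv_a-N_a$. We find that, for $z\in Z$ with $M(z)\ne0$, the subspace $z+\langle v_1(z),\dots,v_\ell(z)\rangle$ lies in $Z$, and the $v_a$ are constant on it wherever $M\ne0$. Hence these subspaces partition the rational points of $Z\setminus\{M=0\}$. Each part has at least $p^\ell/2$ points, so there are at most $2\deg(Z)p^{j-\ell}$ parts.

Finally, \eqref{eq:dense} and Lemma \ref{le:hilbert}(1) give
$$|(\X_S\cap Z)\setminus\{M=0\}|\ge H_Z((N+1)d)\ge\deg(Z)\,d^j/j!.$$
As $d\ge\lfloor c_1p\rfloor$, both lower bounds in the theorem follow.
\end{proof}

\begin{corollary}\label{co:cover}
Let $w:\F_p^N\to\Z$ be $e$-divisible with support $\X$, where $|\X|\le2p^s$ and $s\le e$. Let $Z_0$ be an affine subspace, possibly empty, such that $w$ is prime to $p$ on $\X\setminus Z_0$. Suppose that every affine subspace of dimension $e-s+1$ contains fewer than $cp^{e-s+1}$ points of $\X$. If $p$ is large in terms of $N$, then $\X\setminus Z_0$ is covered by irreducible $s$-dimensional varieties of total degree at most $2/c$, each containing at least $cp^s$ of its points.
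\end{corollary}
\begin{proof}
Suppose that $Z_1,\dots,Z_k$ have been found and that some $z\in\X\setminus Z_0$ is not covered. Choose a rational $S$ of degree at most $1+\sum_{i\ge1}\deg Z_i$ which vanishes at the rational points of $Z_0\cup\dots\cup Z_k$ but not at $z$. Apply Theorem \ref{th:dense}. The hypotheses force $j\le s$ and $\ell\le e-s$, so $j=s$. The new variety $Z$ covers at least $c\deg(Z)p^s$ new points.
\end{proof}

For the graph of a planar function we can take $e=s=n$.

\begin{corollary}\label{co:alg}
For fixed $n$ and large $p$, the graph of a planar function on $\F_p^n$ is covered by irreducible $n$-dimensional varieties of total degree at most $2/c$, each containing at least $cp^n$ of its points. Here $c>0$ depends only on $n$.
\end{corollary}

\section{Component functions}\label{se:comp}

From now on $f$ is planar on $\F_p^3$ and $D=\{(x,f(x))\}$. For $\chi=(v,u)\in\F_p^3\times\F_p^3$ with $u\ne0$, equation \eqref{eq:char} reads
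$$\hat D(\chi)=\sum_x\zeta^{v\cdot x+u\cdot f(x)}=\varepsilon(\chi)\,p\gamma\,\zeta^{g(\chi)},\qquad\varepsilon(\chi)=\pm1.$$
Put $\varepsilon(v,0)=0$. Galois conjugation gives $\varepsilon(t\chi)=\eta(t)\varepsilon(\chi)$ and $g(t\chi)=tg(\chi)$ for $t\in\F_p^*$.

\begin{lemma}\label{le:regular}
The sign $\varepsilon(v,u)=\varepsilon(u)$ does not depend on $v$. Its Fourier transform on $\F_p^3$ is $p\gamma\theta$, where $\theta(0)=0$, $\theta(b)=\pm1$ for $b\ne0$, and $\theta(tb)=\eta(t)\theta(b)$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be a $3\times3$ matrix and put $\varepsilon_\Lambda(u)=\varepsilon(\Lambda u,u)$. For $b\ne0$ let $\Pi$ be the plane $u\cdot b=1$. The sum of $\hat D(\Lambda u,u)$ over $\Pi$ is divisible by $p^2$. Hence $\sum_\Pi\varepsilon_\Lambda$ is divisible by $p$, and it is also odd. Since $\hat\varepsilon_\Lambda(b)=\gamma\sum_\Pi\varepsilon_\Lambda$, Parseval's identity forces
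\begin{equation}\label{eq:plane}
\sum_\Pi\varepsilon_\Lambda=\pm p.
\end{equation}
Consequently $\sum\varepsilon_\Lambda(u)\varepsilon_\Lambda(u')=0$, the sum being over distinct $u,u'\in\Pi$.

Fix $v_0$ and put $\sigma(u)=\sum_t\varepsilon(\Lambda u+tv_0,u)$. Sum the last identity over the matrices $u\mapsto\Lambda u+(s\cdot u)v_0$, where $s\in\F_p^3$. This gives $\sum_\Pi\sigma^2=(\sum_\Pi\sigma)^2$, which is divisible by $p^2$ by \eqref{eq:plane}. So $\sigma^2$ is a function on the projective plane whose sum over the complement of any line is divisible by $p^2$. Adding these sums over the lines through a point shows that $\sigma^2$ is constant modulo $p$ on $\F_p^3\setminus\{0\}$.

The function $\hat D/(p\gamma)$ is $9$-divisible and congruent to $\varepsilon$ modulo $\zeta-1$. By Lemma \ref{le:moment}, $\varepsilon$ is modulo $p$ a polynomial of degree at most $3(p-1)/2$. So $\sigma$ has degree at most $(p-1)/2$, and $\sum_u\sigma(u)^2\equiv0\pmod p$. The constant above is therefore $0$. For $u\ne0$ the integer $\sigma(u)$ is a sum of $p$ signs, so $\sigma(u)=\pm p$. This proves the first claim, and the second follows from \eqref{eq:plane}.
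\end{proof}

Lemma \ref{le:regular} and Fourier inversion in $v$ give
\begin{equation}\label{eq:U}
\sum_{u\ne0}\sum_v\zeta^{g(v,u)-v\cdot x-u\cdot b}=p^3\,\theta(f(x)-b).
\end{equation}
Let $a\in\F_p\setminus\{0,1\}$. For $u\ne0$ we have $\hat D(a\chi)\hat D((1-a)\chi)=\eta(-a(1-a))p^3\zeta^{g(\chi)}$. Hence
\begin{equation}\label{eq:count}
\#\{(z,z')\in D^2:az+(1-a)z'=(x,b)\}=1+\eta(a(1-a))\,\theta(b-f(x)).
\end{equation}
In particular, no three points of $D$ are collinear. Moreover, put $\varphi(t)=f(x_0+th)$ with $h\ne0$. Then \eqref{eq:count} shows that the second divided differences of $\varphi$ satisfy
\begin{equation}\label{eq:secant}
\theta\bigl([t_0,t_1,t_2]\varphi\bigr)=1\quad\text{for all distinct }t_0,t_1,t_2\in\F_p.
\end{equation}

In the rest of the paper, implied constants are absolute, and all varieties are defined by $O(1)$ polynomials of degree $O(1)$. As $p$ is large, the Lefschetz principle allows us to use generic smoothness, biduality and similar results from characteristic zero. \emph{General} means outside a proper subvariety of bounded degree. A $j$-dimensional variety has $O(p^j)$ rational points. If it is irreducible and has $\gg p^j$ of them, then it is rational and most of these points are general. We also use Weil's bound: on such a variety, the sum of $\eta$ over the values of a function is $O(p^{j-1/2})$, unless the function is a square over $\K$.

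A function $\F_p^3\to\F_p$ is \emph{bent} if all its Walsh sums have absolute value $p^{3/2}$. For $u\ne0$, the component $u\cdot f$ is bent, and by Lemma \ref{le:regular} so is $g(\cdot,u)$.

\begin{lemma}\label{le:bent}
Let $B\subset\F_p^4$ be the graph of a bent function. A plane contains $O(p^{3/2})$ points of $B$. An irreducible hypersurface which is covered by planes over $\K$ contains $O(p^{5/2})$ points of $B$.
\end{lemma}
\begin{proof}
The first claim holds because $|\hat B(\chi)|\le p^{3/2}$ for $\chi\ne0$. For the second, we may assume that the hypersurface is rational. If a general point lies on only one plane, then the general rational points lie on $O(p)$ rational planes, and we are done.

Otherwise a general hyperplane section is doubly ruled, so the degree is at most $2$. A smooth quadric threefold contains no plane. So the hypersurface is a cone over a rational point $o$, possibly at infinity, and its rational points lie on $O(p^2)$ lines through $o$. It suffices to show that $O(p^3)$ pairs of points of $B$ are collinear with $o$.

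If $o$ is at infinity, this holds because each nonzero difference occurs at most $p^2$ times. If $o$ is finite, translate it to $0$. By \eqref{eq:char}, which also holds for bent functions, the number of solutions of $z'=\lambda z$ in $B^2$ is $p^2+\eta(\lambda)\kappa$, with $\kappa$ independent of $\lambda\ne0,1$. These numbers are nonnegative, so they are at most $2p^2$.
\end{proof}

\section{The sign function}\label{se:sign}

\begin{proposition}\label{pr:theta}
There is a cubic form $R^*$ over $\F_p$ which is a product of three independent linear forms over $\K$, and such that $\theta(b)=\eta(R^*(b))$ for all but $O(p^2)$ vectors $b$.
\end{proposition}
\begin{proof}
Consider the set $\Gamma=\{(-g(\chi),\chi):u\ne0\}$ in $\F_p^7$, with coordinates $(c,v,u)$.

\emph{Step 1: $\Gamma$ lies on hypersurfaces.} Define $w=\varepsilon(u)$ on $\Gamma$, $w(c,0,0)=p\eta(c)$, and $w=0$ elsewhere. Then $\hat w(-1,z)$ is $p^5/\gamma$ if $-z\in D$, and $0$ otherwise. The values $\hat w(t,z)$ with $t\ne0$ are conjugates of these. By Lemma \ref{le:regular}, $\hat w(0,z)$ is $0$ or $\pm p^4\gamma$. So $w$ is $9$-divisible.

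By \eqref{eq:U}, the nontrivial Fourier coefficients of $\Gamma$ have absolute value at most $p^3$. Hence an affine $4$-space contains at most $2p^3$ points of $\Gamma$. By Corollary \ref{co:cover}, $\Gamma$ is covered by $O(1)$ irreducible hypersurfaces $W$, each containing $\gg p^6$ of its points. They are cones, because $\Gamma$ is invariant under scalars. Their equations involve $c$, because $\Gamma$ is a graph.

Fix one of them, with equation $E$. Let $Z'\subseteq\K^6$ be the closure of the image of the Gauss map $y=\nabla_\chi E/\partial_cE$. Its dimension $\rho$ is the rank of $\Hess E$ on a general tangent space of $W$. Multiply $E$ by $u_1$ and by the equations of the other hypersurfaces, and apply Corollary \ref{co:hess} at a general point of $\Gamma\cap W$. This gives $12-\rho\ge9$. By biduality, the fibre over a general $y\in Z'$ is open in
$$L_y=\{(-\chi\cdot y,\chi):\chi\perp T_yZ'\},$$
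which has dimension $6-\rho$. Some fibre contains $\gg p^{6-\rho}$ points of $\Gamma$. Therefore $\rho=3$, and $\gg p^3$ rational points of $Z'$ are images of general points of $\Gamma\cap W$. We call these points \emph{good}.

\emph{Step 2: the sign on $L_y$.} Choose three rational equations $E_i(Y)$ of $Z'$ such that a maximal minor $J(Y)$ of their Jacobian matrix does not vanish on $Z'$. Cramer's rule gives polynomials $\lambda_i(\chi,Y)$, linear in $\chi$, with $\sum\lambda_i\nabla E_i=J\chi$ whenever $Y\in Z'$ is general and $\chi\perp T_YZ'$. Put
$$Q=J(Y)(c+\chi\cdot Y)-\sum_i\lambda_i(\chi,Y)E_i(Y).$$
For general $z\in W$, this vanishes to second order at $Y=y(z)$. On $T_yZ'$ its Hessian is $J$ times the second fundamental form of $Z'$ in the direction $\chi$. The discriminant is a cubic form $R_y$ on $L_y$. It is nonzero because the $L_y$ sweep out a hypersurface.

Choose a rational multiple $S$ of $\partial_cE$, of bounded degree and not vanishing on $W$, which vanishes at the points of $W$ that are not general and at all points of the support of $w$ outside $\Gamma\cap W$. Apply Lemma \ref{le:identity} with $L_i=E_i(Y)$, $e=9$, $\rho=3$ and $\ell=0$. For good $y$, it says that the function $wS^r\eta(R_y)$ on the rational points of $L_y$ is orthogonal to all polynomials of degree less than $3(p-1)-O(1)$. So this function is a polynomial $G$ of degree $O(1)$. As $G\ne0$ and $G(G^2-S^{2r})$ vanishes at all rational points, we get $G=\pm S^r$. Thus
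\begin{equation}\label{eq:leaf}
z\in\Gamma\quad\text{and}\quad\varepsilon=\pm\eta(R_y)\qquad\text{for all but }O(p^2)\text{ rational }z\in L_y,
\end{equation}
with a sign which depends only on $y$.

\emph{Step 3: $u$ is a coordinate system on $L_y$.} Let $y$ be good, and let $T$ be the set of rational vectors of $T_yZ'$. Summing \eqref{eq:U} over $y+T$ and using \eqref{eq:leaf}, we get $\theta(f(x)-b)=1$ for all but $O(p^2)$ points $(x,b)\in y+T$. We must show that $T_0=\{b:(0,b)\in T\}$ is zero. The sum of $\theta$ over an affine plane is $0$ or $\pm p$, so $\dim T_0\le1$.

Suppose that $\dim T_0=1$. The squares of the sums of $\theta$ over the cosets of $T_0$ add up to less than $p^3$, by Parseval's identity. The cosets whose sum has absolute value at least $4p/5$ come in classes of $p-1$ scalar multiples, so there is at most one such class. Hence they all lie in one plane $u^\perp$. It follows that $u\cdot f(x)=u\cdot b$ for all but $O(p^2)$ points of $y+T$. Then the graph of $u\cdot f$ has $p^2-O(p)$ points in a plane, contrary to Lemma \ref{le:bent}.

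So we may regard $R_y$ as a cubic form in $u$, and $\varepsilon=\pm\eta(R_y)$ outside $O(p^2)$ points. Lemma \ref{le:regular} gives $\sum_u\varepsilon(u)\varepsilon(u+u_0)=-1$ for $u_0\ne0$. Hence $R_y$ is not a polynomial in two linear forms, and in particular it is squarefree. By Weil's bound, the forms $R_y$ for good $y$ are all proportional to one rational cubic $R$, which is the same for all $W$. Since there are $\gg p^3$ good points, $R_y$ is proportional to $R$ for general $y\in Z'$.

\emph{Step 4: $R$ is a product of linear forms.} Suppose that $R$ has an irreducible factor $R_1$ over $\K$ of degree at least $2$. It can be taken rational, so $R_1(u)=0$ at $\gg p^5$ points of $\Gamma$. Hence, for some $W$, a $5$-dimensional component $H$ of $W\cap\{R_1=0\}$ contains $\gg p^5$ points of $\Gamma$.

Consider the $5$-dimensional variety of pairs $(y,z)$ with $y$ general, $z\in L_y$ and $R_1(u)=0$. As $R_y(u)=0$, the map $(y,z)\mapsto z$ has a differential which is nowhere injective, even for fixed $u$. So its image has dimension at most $4$. Now $W$ is the union of the $3$-spaces in the closure of the family $\{L_y\}$, and the boundary of this family has dimension at most $2$. Therefore $H$ is the union of an irreducible family of boundary $3$-spaces.

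Each of these spaces projects to a linear subspace of $\{R_1=0\}$, and such a subspace has dimension at most $1$. So the fibre of $H$ over any $u\ne0$ is covered by planes. For some rational $u\ne0$, this fibre has a $3$-dimensional component containing $\gg p^3$ points of the graph of the bent function $-g(\cdot,u)$. This contradicts Lemma \ref{le:bent}.

Thus $R$ is a product of three independent linear forms, that is, a multiple of the norm form of a product of finite fields. By the evaluation of quadratic Gauss sums, the Fourier transform of $\eta(R)$ is $p\gamma\,\eta(R^*)$, where $R^*$ is a rational multiple of the product of the dual linear forms. The proposition follows from Parseval's identity.
\end{proof}

\section{Restriction to lines}\label{se:lines}

Write $R^*=b_1b_2b_3$, where the linear forms $b_i$ are permuted by the Frobenius map. Let $Z_1,\dots,Z_k$ be the threefolds of Corollary \ref{co:alg}. Each of them dominates the $x$-space, because $D$ is a graph.

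For $x_0,h\in\F_p^3$ with $h\ne0$ put $\varphi(t)=f(x_0+th)$. Call a triple of distinct $t_i$ \emph{exceptional} if $\eta(R^*([t_0,t_1,t_2]\varphi))\ne1$. By \eqref{eq:count}, a given vector is the divided difference for $O(p^6)$ tuples $(x_0,h,t_0,t_1,t_2)$. By \eqref{eq:secant} and Proposition \ref{pr:theta}, there are $O(p^8)$ exceptional tuples. Hence all but a fraction $O(p^{-1/2})$ of the pairs $(x_0,h)$ are \emph{typical}: there are at most $p^{5/2}$ exceptional triples, and the part of $\bigcup Z_i$ above the line is a curve.

Fix a typical line. An \emph{arc} is a component of this curve which contains at least $p^{0.95}$ \emph{graph points} $(t,\varphi(t))$. Arcs are rational, and they cover all but $O(p^{0.95})$ graph points. No arc is a line. For three arcs $C_0,C_1,C_2$, not necessarily distinct, the value of $R^*$ on the divided difference is a nonzero function on $C_0\times C_1\times C_2$. Up to sign it is
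$$F=\frac{\Delta_1\Delta_2\Delta_3}{\prod_{r<s}(t_r-t_s)^3},$$
where $\Delta_i$ is the determinant whose rows are the values of $(1,t,b_i)$ at the three points $P_0,P_1,P_2$. For divisors we use the smooth projective models of the arcs.

\begin{lemma}\label{le:fibre}
A prime divisor along which $F$ has odd order is a fibre of one of the three projections.
\end{lemma}
\begin{proof}
Suppose not. After permuting the factors, the slice of the divisor at a general $P_2$ has a component dominating both $C_0$ and $C_1$. Then $F(\cdot,P_1,P_2)F(\cdot,P_1',P_2)$ is not a square over $\K$, for all but $O(p)$ rational pairs $(P_1,P_1')$. By Weil's bound and the Cauchy--Schwarz inequality, the sum of $\eta(F)$ over the triples of graph points is $O(p^{11/4})$. But this sum is at least $p^{2.85}-O(p^{5/2})$.
\end{proof}

\begin{lemma}\label{le:field}
The Frobenius map permutes $b_1,b_2,b_3$ cyclically.
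\end{lemma}
\begin{proof}
Take $C_0=C_1=C_2=C$. For general $A_1,A_2\in C$, the function
$$P_0\mapsto F(P_0,P_1,P_2)F(P_0,A_1,A_2)$$
has an even divisor by Lemma \ref{le:fibre}. Half of this divisor is a $2$-torsion point of the Jacobian. This point does not vary with $(P_1,P_2)$, so it is zero. Repeating the argument, we see that $F$ is a square times a product of three functions of one point each. So, for a general rational triple $(A_0,A_1,A_2)$, the function
$$F(P_0,P_1,P_2)F(P_0,A_1,A_2)F(A_0,P_1,A_2)F(A_0,A_1,P_2)$$
is a square over $\K$. Its value at $(A_0,A_1,A_2)$ shows that it is a square over $\F_p$. By averaging, we can choose graph points $A_i$ such that the last three factors are nonzero squares at $P_0=P_1=P_2=P$, for all but $O(p^{0.6})$ graph points $P\in C$. For these $P$, apart from $O(1)$ further exceptions, $F(P,P,P)$ is a square or zero.

For general $z\in Z_1$, let $Q_z(h)$ be the quadratic Taylor term of the branch of $Z_1$ through $z$, regarded as a function of $x$. At the point $P$ corresponding to $z$ we have $F(P,P,P)=R^*(Q_z(h))$. So $R^*(Q_z(h))$ is a nonsquare for only $o(p^6)$ pairs $(z,h)$ with $z\in D\cap Z_1$. Put $Q_i=b_i\circ Q_z$. By Weil's bound, the sextic $Q_1Q_2Q_3$ is a square over $\K$, possibly zero, for general $z\in Z_1$.

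Suppose that $u\cdot Q_z$ has rank at most $1$ for some rational $u\ne0$ and general $z$. Then the projection of $Z_1$ to $(x,u\cdot b)$ is covered by planes, since the fibres of its Gauss map are linear. This contradicts Lemma \ref{le:bent}. In particular no $Q_i$ vanishes identically, because the linear relations on $Q_z$ form a rational space.

Now assume that the lemma is false, so that $b_1$, say, is rational. Then $Q_1$ has rank at least $2$. Suppose that $Q_1$ is proportional to $Q_2$, so that $Q_3$ has rank $1$. Then $b_3$ is not rational, so it is conjugate to $b_2$. Hence $Q_1$ is also proportional to $Q_3$, which is absurd. Similarly $Q_1$ is not proportional to $Q_3$. It follows that $Q_1=ll'$, where $l$ divides $Q_2$ and $l'$ divides $Q_3$.

Thus $Q_z$ vanishes on the kernel of $Q_1$. This kernel is the direction of the Gauss fibre of the projection of $Z_1$ to $(x,b_1)$. So these fibres lift to lines in $Z_1$. The general rational points of $Z_1$ therefore lie on $O(p^2)$ lines. This is impossible, since $|D\cap Z_1|\gg p^3$ and no three points of $D$ are collinear.
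\end{proof}

We now identify the target of $f$ with $\F_{p^3}$ by means of $b_1$. Then $R^*$ is the norm, and a triple is exceptional if and only if its divided difference is not a nonzero square in $\F_{p^3}$.

\begin{lemma}\label{le:parabola}
On a typical line, $\varphi$ agrees with a quadratic polynomial at all but $O(p^{0.95})$ points.
\end{lemma}
\begin{proof}
Project the arcs to the $(t,b_1)$-plane. No image is a line, for otherwise, by conjugation, the arc would be a line. We claim that the union of the images is a conic.

If not, a general line meets the union transversally in at least three points. This gives arcs $C_0,C_1,C_2$ and a prime divisor $\mathcal D$ of their product which dominates each pair of factors. Along $\mathcal D$ the $t_r$ are distinct, the $\Delta_i$ are regular, and $\Delta_1$ has a simple zero. By Lemma \ref{le:fibre}, another determinant, say $\Delta_2$, vanishes on $\mathcal D$. So $\mathcal D$ consists of collinear triples on the images $C_r'$ of the arcs in $(t,b_1,b_2)$-space.

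We argue as in the trisecant lemma. If one point of the triple is fixed, the lines sweep out a cone, so the tangents at the other two points are coplanar. Hence projection of $C_0'$ from a general tangent of $C_1'$ or $C_2'$ is constant, and the three curves lie in one plane. That is, a combination of $b_1$ and $b_2$ with nonzero coefficients is one affine function of $t$ on all three arcs. By conjugation, $\Delta_1$, $\Delta_2$ and $\Delta_3$ are proportional. Then $F$ has order $3$ along $\mathcal D$, contrary to Lemma \ref{le:fibre}.

So all but $O(p^{0.95})$ graph points lie on an irreducible conic over $\F_{p^3}$. Choose two general graph points on it, with abscissae $t_0,t_1$ and chord $y=l(t)$, such that
$$\Phi(t)=\frac{\varphi(t)-l(t)}{(t-t_0)(t-t_1)}$$
is a nonzero square in $\F_{p^3}$ for all but $o(p)$ values of $t\in\F_p$. Suppose that the conic is not the graph of a quadratic polynomial. Then it is
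$$y=a(t)+\frac{\kappa}{t-\alpha}\qquad\text{or}\qquad(y-a(t))^2=\delta(t),$$
where $a$ is affine and $\delta$ is squarefree of degree $1$ or $2$.

In the first case $\Phi$ is a constant divided by $t-\alpha$. In the second case $\delta(t)$ is a square for almost all $t$. By Weil's bound, the norm of a linear polynomial is a nonsquare for about half of all $t$. This leaves only the second case with $\deg\delta=2$.

Let $\Phi_+$ and $\Phi_-$ be the values of $(y-l(t))/((t-t_0)(t-t_1))$ on the two branches. Then
$$\Phi_+\Phi_-=\frac{\kappa'}{(t-t_0)(t-t_1)},\qquad\kappa'\ne0.$$
Let $C$ be an arc, and let $F_\pm$ be the functions on $C$ obtained by multiplying the three conjugates of $\Phi_\pm$. The function field of $C$ is generated by the square roots of the conjugates of $\delta$. So $C$ is unramified above $t=\infty$ and $t=t_0$. Both $F_+$ and $F_-$ have order $3$ above $\infty$, and $F_+F_-$ has order $-3$ above $t_0$. By Weil's bound, $F_+$ and $F_-$ are both nonsquares at $(1/4+o(1))p$ rational points of $C$. So for $\gg p$ values of $t$, neither point of the conic gives a square. This is a contradiction.
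\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Proposition \ref{pr:group}, we may assume that $D$ is the graph of a planar function $f$. By Lemma \ref{le:parabola},
$$f(x+3h)-3f(x+2h)+3f(x+h)-f(x)=0$$
for all but $o(p^6)$ pairs $(x,h)$. By the low degree test of Rubinfeld and Sudan \cite{RSu}, a function with this property agrees with a quadratic map at all but $o(p^3)$ points. The graph of this map contains $\gg p^3$ points of each $Z_i$, so it equals $Z_i$. As the $Z_i$ cover $D$, the function $f$ is quadratic.

Finally, every quadratic planar function on $\F_{p^3}$ is equivalent to $x^2$ or $x^{p+1}$, by the results of Menichetti \cite{Menichetti} and of Coulter and Henderson \cite{CH}.
\end{proof}

Corollary \ref{co:alg} holds for every $n$, but the parity argument behind \eqref{eq:plane} is special to $n=3$. This suggests the following step towards the general conjecture.

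\begin{problem}
Let $f$ be planar on $\F_p^n$, where $n\ge4$ and $p$ is large. Is the sign $\varepsilon(v,u)$ independent of $v$?
\end{problem}

\end{document}
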